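\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[equation]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\bir}{\dashrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Div}{Div}

\title{A Sarkisov-type rigidity criterion for Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Sarkisov's rigidity theorem for Mori fibre spaces $X\to Z$ with base and fibres of any dimension. Assume that the generic fibre is birationally rigid and K-semistable, and let $\lambda$ be the pullback of the CM line bundle to a smooth model $\tilde Z$ of the base. We show that $X$ is birationally rigid if $K_{\tilde Z}+\epsilon\lambda$ is pseudo-effective, where $\epsilon>0$ depends only on the relative dimension. Nothing is assumed about the special fibres. For del Pezzo fibrations of degree $k\le 3$, any $\epsilon<\frac{1}{3k(k+1)}$ works.
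\end{abstract}

\maketitle

\section{Introduction}

Varieties are complex unless another ground field is specified. A general hypersurface of bidegree $(3,1)$ in $\PP^3\times\PP^m$ is rational, although the generic fibre of its projection to $\PP^m$ is a birationally rigid cubic surface. It has long been expected that such behaviour disappears once a fibration is sufficiently twisted over its base. The model case is Sarkisov's theorem \cite{Sa82}: a standard conic bundle over $Z$ with discriminant $\Delta$ has only one conic bundle structure if $|4K_Z+\Delta|\neq\emptyset$.

We consider the problem of finding such a criterion when the fibres have higher dimension. Over $\PP^1$ there are strong results for smooth del Pezzo fibrations of degree at most $3$, due to Pukhlikov \cite{Pu98} and Grinenko \cite{Gr00}; see also \cite{Co00}. Certain singularities are allowed in \cite{Kr18}\cite{Ok20}\cite{AK22}, and non-rigid del Pezzo fibrations are studied in \cite{SC11} through the geography of log models. Over bases of higher dimension, Pukhlikov \cite{Pu15} proved rigidity for fibrations in which \emph{every} fibre has mild singularities and good lc thresholds. In applications this bounds the dimension of the base in terms of that of the fibres, and it excludes, for example, cubic surface fibrations with singular fibres.

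We measure twisting by the variation of the general fibres, so that the special fibres play no part. Let $f\colon X\to Z$ be a contraction of projective varieties whose general fibres are K-semistable Fano varieties. It gives a rational map $\mu$ from $Z$ to the K-moduli space, which carries the ample CM $\Q$-line bundle $\Lambda$ (see \ref{ss-moduli}). A \emph{moduli model} of $Z$ is a smooth projective birational model $\tilde Z$ on which $\mu$ is a morphism, and on it we put
$$
\lambda:=\mu^*\Lambda .
$$
Whether $K_{\tilde Z}+\epsilon\lambda$ is pseudo-effective does not depend on the choice of $\tilde Z$.

We start with del Pezzo fibrations, where the constant is explicit. Their general fibres are K-semistable in degree at most $3$, by \cite{Ti90}. Our Mori fibre spaces may have arbitrary $\Q$-factorial terminal singularities.

\begin{thm}\label{t-dp}
Let $X\to Z$ be a Mori fibre space with $\dim Z\ge1$ whose generic fibre is a del Pezzo surface of degree $k\le 3$. Assume that $K_{\tilde Z}+\epsilon\lambda$ is pseudo-effective for some
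$$
0<\epsilon<\frac{1}{3k(k+1)}.
$$
Then
\begin{enumerate}
\item every birational map from $X$ to a Mori fibre space $X'\to Z'$ descends to a birational map $Z\bir Z'$;
\item $X\to Z$ is birationally rigid, and in particular $X$ is not rational.
\end{enumerate}
\end{thm}

For cubic surfaces the criterion can be put in the same shape as Sarkisov's.

\begin{cor}\label{c-cubic}
Let $X\to Z$ be a Mori fibre space over a smooth base of positive dimension whose generic fibre is a cubic surface. Let $\Delta$ be a reduced divisor on $Z$ such that the fibre over a general point of each component is a singular cubic surface with only nodes. Assume that, for some $0<t<\frac1{144}$, the pair $(Z,t\Delta)$ is canonical and $K_Z+t\Delta$ is pseudo-effective. Then $X\to Z$ is birationally rigid.
\end{cor}

The divisor $\Delta$ need not be the whole discriminant. For instance, a cubic surface fibration over $\PP^1$ with more than $288$ nodal fibres is rigid, whatever its other fibres are.

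The same criterion holds in every relative dimension.

\begin{thm}\label{t-general}
For each natural number $d$ there is $\epsilon>0$ with the following property. Let $X\to Z$ be a Mori fibre space of relative dimension $d$ with $\dim Z\ge 1$. Assume that
\begin{itemize}
\item the generic fibre is birationally rigid over $\C(Z)$,
\item the general fibres are K-semistable, and
\item $K_{\tilde Z}+\epsilon\lambda$ is pseudo-effective.
\end{itemize}
Then
\begin{enumerate}
\item every birational map from $X$ to a Mori fibre space $X'\to Z'$ descends to a birational map $Z\bir Z'$;
\item $X\to Z$ is birationally rigid, and in particular $X$ is not rational.
\end{enumerate}
\end{thm}

Examples \ref{e-twist} and \ref{e-fibre} show that neither the last nor the first assumption can be dropped. Example \ref{e-model} shows that $\tilde Z$ cannot be replaced by $Z$.

\begin{cor}\label{c-hyp}
Let $X\subset\PP^n\times\PP^m$ be a general hypersurface of bidegree $(n,r)$, where $n\ge3$ and $m\ge1$. Then $X\to\PP^m$ is birationally rigid in each of the following cases:
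\begin{enumerate}
\item $n=3$ and $2r>9(m+1)$;
\item $n\ge4$ and $r\ge N(m+1)$, where $N$ depends only on $n$.
\end{enumerate}
\end{cor}

We know of no earlier rigidity result for cubic surface fibrations over a rational base of dimension at least $2$. Our constants are not optimal: where \cite{Pu98} or \cite{Pu15} applies, it gives better bounds. For $d\ge3$ our $\epsilon$ comes from \cite{B21} and is not explicit.

Both theorems rest on the following statement about log Calabi-Yau fibrations. It says that the moduli divisor of the canonical bundle formula dominates a definite multiple of $\lambda$.

\begin{thm}\label{t-lcy}
Let $f\colon X\to Z$ be a contraction of normal projective varieties with $X$ $\Q$-factorial and $\dim Z\ge 1$. Let $B\ge0$ be a $\Q$-divisor with $K_X+B\sim_\Q0/Z$, and let $c>1$ be rational. Assume that a general fibre $F$ is a K-semistable Fano variety of dimension $d$ with $(-K_F)^d=v$, and that $(F,cB|_F)$ is klt. Let $\tilde Z\to Z$ be a sufficiently high resolution and $M_{\tilde Z}$ the moduli divisor of $(X,B)\to Z$ on it. Then
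$$
M_{\tilde Z}-\frac{c-1}{c(d+1)v}\,\lambda
$$
is pseudo-effective.
\end{thm}

Here is an outline. A second Mori fibre space structure on $X$ gives a mobile boundary $B$. After an MMP over $Z$ we have a log Calabi-Yau fibration with the same generic fibre, on which $B$ has canonical singularities. By Theorem \ref{t-lcy}, $K_X+B$ is then the pullback of a big divisor, and this identifies the two structures. To prove Theorem \ref{t-lcy} we restrict to a curve and fill in the family with K-semistable fibres. Over each point of the curve we choose a divisor computing the lc threshold of the fibre, and we control it by inversion of adjunction.

The first half of this argument is a form of the Noether-Fano method \cite{Sa82}\cite{Co00}. In the second half, the idea of lifting basis type divisors from a special fibre comes from Blum and Xu \cite{BX19}. The resulting estimate is of the kind known as CM minimisation, see \cite{Ha24} and the references there. Positivity of direct images was applied to the CM line bundle in \cite{CP21}\cite{XZ20}.

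\section{Examples}

The following examples explain the assumptions of Theorem \ref{t-general}.

\begin{exam}\label{e-twist}
Some twisting is necessary. Let $X\subset\PP^3\times\PP^m$ be general of bidegree $(3,1)$. The generic fibre of $X\to\PP^m$ is a smooth cubic surface of Picard number one, hence it is rigid. But the general fibres of $X\to\PP^3$ are linear spaces, so $X$ is rational.
\end{exam}

\begin{exam}\label{e-fibre}
No amount of twisting compensates for a non-rigid generic fibre. Let $F$ be a smooth intersection of two quadrics in $\PP^5$ over $\C(\PP^1)$ which contains a line and has non-constant moduli. Take a smooth projective model over $\PP^1$ with generic fibre $F$ and run an MMP over $\PP^1$. As $\rho(F)=1$, we obtain a Mori fibre space $X\to\PP^1$ with generic fibre $F$. Its general fibres are K-stable \cite{AGP06}, so $\deg\lambda>0$, and base change makes $\deg\lambda$ as large as we like. Projection from the line shows that $X$ is always rational.
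\end{exam}

\begin{exam}\label{e-model}
The moduli map has to be resolved. Take $m=2$ in Example \ref{e-twist}. The pushdown of $\lambda$ to $\PP^2$ has degree $8$, by the computation in \ref{ss-cubics}. Choose a Cremona map $\psi$ of $\PP^2$ of degree $q$ which sends general lines to curves missing the indeterminacy points of $\mu$. Pull back the generic fibre by $\psi$. The total space is still rational, but now the pushdown of $\lambda$ to $\PP^2$ has degree $8q$.
\end{exam}

\section{Preliminaries}

\subsection{Pairs and the MMP}
We follow \cite{KM98}, except that $a(E,X,B)$ is the \emph{log} discrepancy. Thus $(X,B)$ is canonical (resp. terminal) if $a(E,X,B)\ge1$ (resp. $>1$) for every exceptional $E$. A \emph{contraction} is a projective morphism $f\colon X\to Z$ with $f_*\OO_X=\OO_Z$. Fano varieties are klt. All the MMP's that we run are provided by \cite{BCHM10}.

\subsection{Mori fibre spaces and rigidity}\label{ss-rigid}
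A \emph{Mori fibre space} is a contraction $X\to Z$ of normal projective varieties such that $X$ is $\Q$-factorial and terminal, $\rho(X/Z)=1$, $-K_X$ is ample over $Z$, and $\dim Z<\dim X$. It is \emph{birationally rigid} if every birational map to a Mori fibre space $X'\to Z'$, after composition with a birational self-map of $X$, descends to a birational map $Z\bir Z'$ and induces an isomorphism of the generic fibres.

These definitions make sense over any field $K$ of characteristic zero. A Mori fibre space $F\to\operatorname{Spec}K$ is rigid exactly when every Mori fibre space over $K$ birational to $F$ is isomorphic to $F\to\operatorname{Spec}K$. This holds for smooth del Pezzo surfaces of degree at most $3$ and Picard number one \cite{Is96}. It also holds for smooth hypersurfaces of degree $n$ in $\PP^n$ with $n\ge4$, by \cite{dF13} and the Noether-Fano inequality. Over $\C$ these hypersurfaces are K-stable \cite{Ft19}.

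\subsection{Basis type divisors}\label{ss-delta}
Let $F$ be a Fano variety and $m$ a sufficiently divisible natural number. An \emph{$m$-basis type divisor} is a divisor $\frac1{mN}\sum_{i=1}^N\Div(r_i)$ where $r_1,\dots,r_N$ is a basis of $H^0(F,-mK_F)$. Let $\delta_m(F)$ be the infimum of the lc thresholds of these divisors. Then $\delta_m(F)$ converges as $m\to\infty$, and $F$ is K-semistable if and only if the limit is at least $1$ \cite{FO18}\cite{BJ20}.

\subsection{K-moduli}\label{ss-moduli}
A \emph{K-semistable family} over a smooth variety $S$ is a flat projective morphism $g\colon Y\to S$ such that $Y$ is normal, $-K_{Y/S}$ is $\Q$-Cartier and ample over $S$, and all fibres are K-semistable Fano varieties. Fix their dimension $d$ and volume $v$. We use the following results; see \cite{CP21}\cite{XZ20}\cite{LXZ22} and the book \cite{Xu25}.
\begin{itemize}
\item There is a projective K-moduli space with an ample $\Q$-line bundle $\Lambda$. Each K-semistable family defines a morphism $\mu$ from $S$ to this space, compatibly with base change, and
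$$
\mu^*\Lambda\sim_\Q-g_*\big((-K_{Y/S})^{d+1}\big).
$$
Non-isomorphic K-stable fibres have distinct images.
\item A K-semistable family over an open subset of a smooth projective curve extends, after a finite base change, to a K-semistable family over the whole curve.
\end{itemize}

\subsection{Cubic surfaces}\label{ss-cubics}
Let $U\subset\PP^{19}$ be the locus of GIT semistable cubic surfaces. It contains all cubics with at worst nodes. The universal cubic over $U$ is a K-semistable family \cite{OSS16}, so its moduli map factors through the projective GIT quotient of $U$.

Let $h$ and $H$ be the hyperplane classes of $\PP^3$ and $\PP^{19}$. The universal cubic has class $3h+H$ and relative anti-canonical class $h-H$. The coefficient of $h^3H$ in $(h-H)^3(3h+H)$ is $-8$, so $\Lambda$ pulls back to $8H|_U$. The discriminant is an invariant of degree $32$. Hence, for sufficiently divisible $j$, its $j$-th power is a section of the pullback of $4j\Lambda$ to the GIT quotient.

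\subsection{Canonical bundle formula}\label{ss-cbf}
Let $f\colon X\to Z$ be a contraction of normal projective varieties, and let $B$ be a $\Q$-divisor with $K_X+B\sim_\Q f^*D$. Assume that $B$ is effective and $(X,B)$ is klt over the generic point of $Z$. For a prime divisor $P$ on $Z$, let $t_P$ be the lc threshold of $f^*P$ with respect to $(X,B)$ over the generic point of $P$. The discriminant and moduli divisors are
$$
B_Z=\sum(1-t_P)P,\qquad M_Z=D-K_Z-B_Z .
$$
If $B\ge0$, then $B_Z\ge0$. Crepant pullback defines these divisors on all higher models of $Z$, compatibly with pushdown. The $\Q$-linear class of the moduli divisor depends only on the generic fibre of $(X,B)$. By \cite{Am04}, it commutes with finite base change, and there is a resolution $\tilde Z\to Z$ such that the moduli divisor on every higher model is the pullback of $M_{\tilde Z}$. In Theorem \ref{t-lcy}, ``sufficiently high'' means a moduli model with this property.

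\subsection{Weak positivity}\label{ss-wp}
Let $h\colon W\to C$ be a contraction from a smooth projective variety onto a curve, let $(W,\Delta)$ be lc, and let $l$ be a natural number with $l\Delta$ integral. Then $h_*\OO_W(l(K_{W/C}+\Delta))$ is weakly positive \cite[Theorem 1.1]{Fn17}. In particular, its degree is non-negative.

\section{Base of dimension one}

In this section we prove Theorem \ref{t-lcy} for K-semistable families over curves. The general case will be reduced to this one.

\begin{proposition}\label{p-curve}
Let $g\colon Y\to C$ be a K-semistable family over a smooth projective curve, with fibres of dimension $d$ and volume $v$. Let $B\ge0$ be a horizontal $\Q$-divisor with $K_Y+B\sim_\Q0/C$, and let $c>1$ be a rational number such that $(Y,cB)$ is klt over the generic point of $C$. Let $M$ be the moduli divisor of $(Y,B)\to C$. Then
$$
-(-K_{Y/C})^{d+1}\le\frac{c}{c-1}\,(d+1)\,v\,\deg M .
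$$
\end{proposition}

\begin{proof}
\emph{Step 1.} Put $L=-K_{Y/C}$ and $\eta=c-1$. A finite base change multiplies both sides of the inequality by its degree. So by semistable reduction \cite[Theorem 7.17]{KM98} we may assume that there is a resolution $\pi\colon W\to Y$ with the following property. Each fibre $W_y$ of $h=g\circ\pi$ is reduced, and together with the exceptional locus and the birational transform of $B$ it forms a simple normal crossing divisor.

Write $K_W+B_W=\pi^*(K_Y+B)$. For $y\in C$, choose a component $G_y$ of $W_y$ whose coefficient $b_y$ in $B_W$ is as large as possible. Then $G_y$ computes the lc threshold $1-b_y$ of the fibre, and the discriminant divisor is $\Sigma=\sum b_y\,y$. Thus
\begin{equation}\label{e-classes}
K_{W/C}+B_W\sim_\Q h^*(\Sigma+M),\qquad B\sim_\Q L+g^*(\Sigma+M).
\end{equation}
Put $a_y=a(G_y,Y,Y_y)$. Since $G_y$ has multiplicity one in $W_y$, we have
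\begin{equation}\label{e-ay}
a_y=a(G_y,Y,0)-1=\ord_{G_y}B-b_y .
\end{equation}
If $W_y$ is irreducible, then $G_y$ is the birational transform of $Y_y$ and $a_y=0$. So only finitely many $a_y$ are non-zero.\\

\emph{Step 2.} Let $\Theta=B_W+\eta\pi^*B$, so that $K_W+\Theta=\pi^*(K_Y+cB)$. Let $\Delta$ be the positive part of the horizontal part of $\Theta$. By assumption its coefficients are less than $1$, so $(W,\Delta)$ is klt. Define
$$
Q=\frac1\eta\,(\Delta-\Theta+c\,h^*\Sigma).
$$
By \eqref{e-classes}, $K_{W/C}+\Theta\sim_\Q\eta\pi^*L+c\,h^*(\Sigma+M)$, hence
\begin{equation}\label{e-Q}
\frac1\eta(K_{W/C}+\Delta)\sim_\Q\pi^*L+Q+\frac c\eta\,h^*M .
\end{equation}
The horizontal part of $Q$ is effective and exceptional over $Y$. By \eqref{e-ay}, the coefficient of $G_y$ in $Q$ is
$$
\frac1\eta\,(-b_y-\eta\ord_{G_y}B+c\,b_y)=-a_y .
$$

For sufficiently divisible $m$, consider the vector bundles
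$$
\mathcal E_m=g_*\OO_Y(mL),\qquad \mathcal R_m=h_*\OO_W(m\pi^*L+mQ).
$$
They agree at the generic point of $C$, by the description of the horizontal part of $Q$. Let $N_m$ be their rank. Applying \ref{ss-wp} with $l=m/\eta$ and using \eqref{e-Q}, we get
\begin{equation}\label{e-degR}
\deg\mathcal R_m\ge-mN_m\,\frac c\eta\,\deg M .
\end{equation}

\emph{Step 3.} We compare the two bundles at a point $y\in C$. Let $t$ be a local parameter at $y$. By the theorem on elementary divisors, there are a basis $r_1,\dots,r_{N_m}$ of the stalk $\mathcal E_{m,y}$ and integers $k_i$ such that the $t^{k_i}r_i$ form a basis of $\mathcal R_{m,y}$. Put $k_y=\sum_ik_i$, so that
$$
\deg\mathcal E_m=\deg\mathcal R_m+\sum_{y\in C}k_y .
$$
As $t^{k_i}r_i$ is a local section of $\mathcal R_m$ and $\ord_{G_y}t=1$, Step 2 gives
$$
k_i+\ord_{G_y}\Div(r_i)\ge ma_y .
$$
Near $Y_y$, let $\Gamma=\frac1{mN_m}\sum\Div(r_i)$. Summing over $i$, we find
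$$
\frac{k_y}{mN_m}\ge a_y-\ord_{G_y}\Gamma .
$$

By Kawamata-Viehweg vanishing and base change, the $r_i$ restrict to a basis of $H^0(Y_y,-mK_{Y_y})$. So $\Gamma|_{Y_y}$ is an $m$-basis type divisor, and $(Y_y,\delta_m(Y_y)\Gamma|_{Y_y})$ is lc. By inversion of adjunction \cite{Ka07}, $(Y,Y_y+\delta_m(Y_y)\Gamma)$ is lc near $Y_y$. Evaluating on $G_y$ gives $\delta_m(Y_y)\ord_{G_y}\Gamma\le a_y$. In particular $a_y\ge 0$, and
$$
\frac{k_y}{mN_m}\ge a_y\Big(1-\frac1{\delta_m(Y_y)}\Big).
$$

\emph{Step 4.} Together with \eqref{e-degR} this gives
$$
\frac{\deg\mathcal E_m}{mN_m}\ge-\frac c\eta\deg M+\sum_{y\in C}a_y\Big(1-\frac1{\delta_m(Y_y)}\Big).
$$
The sum runs over a finite set independent of $m$. All the fibres are K-semistable, so by \ref{ss-delta} the limit of the sum is non-negative. Since $L$ is ample over $C$, Riemann-Roch gives
$$
\deg\mathcal E_m=\frac{L^{d+1}}{(d+1)!}\,m^{d+1}+O(m^d),\qquad N_m=\frac v{d!}\,m^d+O(m^{d-1}).
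$$
Letting $m\to\infty$ we obtain
$$
\frac{L^{d+1}}{(d+1)v}\ge-\frac c\eta\deg M,
$$
which is the required inequality.
\end{proof}

\section{Preparations}

We now produce the log Calabi-Yau fibration to which Theorem \ref{t-lcy} will be applied, and bound the number $c$ for it.

\subsection{An MMP over the base}

\begin{lem}\label{l-mmp}
Let $X\to Z$ be a Mori fibre space whose generic fibre is birationally rigid. Let $W\to X$ be a resolution and $H$ a big semi-ample $\Q$-divisor on $W$. Let $a$ be the smallest real number such that $K_W+aH$ is pseudo-effective over $Z$. Then $a$ is a positive rational number, and there are a birational map $W\bir V$ over $Z$ and a Mori fibre space $g\colon V\to T$ over $Z$ such that
\begin{itemize}
\item $T\to Z$ is birational, and $V\to Z$ and $X\to Z$ have isomorphic generic fibres.
\end{itemize}
Moreover, let $l>4a$ be sufficiently divisible, let $\mathcal H$ be the birational transform of $|lH|$ on $V$, and let $B$ be $\frac al$ times a general member of $\mathcal H$. Then
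\begin{itemize}
\item $(V,B)$ is canonical and $B$ is big,
\item $K_V+B\sim_\Q g^*D$ for some $\Q$-divisor $D$ on $T$, and
\item the section rings of $K_W+aH$ and $D$ agree in sufficiently divisible degrees.
\end{itemize}
\end{lem}

\begin{proof}
The general fibres of $W\to Z$ are uniruled, so $a>0$. Let $B_W$ be $\frac al$ times a general member of $|lH|$. This member is smooth, irreducible and big, so $(W,B_W)$ is terminal and no birational contraction contracts $B_W$.

Run an MMP on $K_W+B_W$ over $Z$. As $B_W$ is big, it ends with a good minimal model $(V_1,B_1)$. Let $V_1\to T_1$ be the contraction defined by $K_{V_1}+B_1$ over $Z$. The contracted divisors have coefficient $0$ in $B_W$, so $(V_1,B_1)$ is terminal, hence so is $V_1$. By the choice of $a$, the divisor $K_W+B_W$ is not big over $Z$, so $\dim T_1<\dim V_1$.

Now $-K_{V_1}\equiv B_1$ is big over $T_1$. Therefore an MMP on $K_{V_1}$ over $T_1$ ends with a Mori fibre space $g\colon V\to T$. This MMP is crepant for $K_{V_1}+B_1$, and again it only contracts divisors with coefficient $0$. So $(V,B)$ is canonical and $K_V+B$ is trivial over $T$. Intersecting with a curve contracted by $g$ shows that $a$ is rational. This proves the last three assertions. Both MMP's depend only on the class of $B_W$, so the general member may be chosen after $V$ has been fixed.

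Over the generic point of $Z$, the morphism $V\to T$ is a Mori fibre space birational to the generic fibre of $X\to Z$. By rigidity it is isomorphic to that fibre, with base $\operatorname{Spec}\C(Z)$. This gives the first assertion.
\end{proof}

\subsection{Singularities on the general fibre}

The next lemma is the source of the constants in our theorems.

\begin{lem}\label{l-lct}
In Lemma \ref{l-mmp}, let $F$ be a general fibre of $g$, of dimension $d$, and let $B_F=B|_F$.
\begin{enumerate}
\item There are rational numbers $c_d>1$ and $v_d$, depending only on $d$, such that $(F,c_dB_F)$ is klt and $(-K_F)^d\le v_d$.
\item If $d=2$ and $K_F^2=k$, then $(F,cB_F)$ is klt for every $1<c<1+\frac1k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The variety $F$ is a terminal Fano variety, so it lies in a bounded family \cite[Theorem 1.1]{B21}. This gives $v_d$. It also gives a very ample divisor $A$ on $F$, with $A^d$ bounded, such that $A+K_F\sim_\Q A-B_F$ is ample. The pair $(F,B_F)$ is canonical with coefficients less than $\frac14$, so it is $\frac12$-lc. Under these conditions \cite[Theorem 1.8]{B21} gives $\tau>0$, depending only on $d$ and the bound on $A^d$, such that $(F,B_F+\tau B_F)$ is lc. Take any rational $c_d\in(1,1+\tau)$.

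(2) Here $F$ is smooth, and $\mathcal H|_F$ has finitely many base points. The coefficient of $cB_F$ is less than $1$. So by Bertini on a log resolution of $\mathcal H$, it is enough to show that
$$
\frac la\,\lct_p(\mathfrak a)\ge1+\frac1k
$$
for the base ideal $\mathfrak a$ at each base point $p$. Let $e(\mathfrak a)$ be the Hilbert-Samuel multiplicity at $p$, and put
$$
e_1=\frac al\,\ord_p\mathfrak a,\qquad e_2=\Big(\frac al\Big)^2e(\mathfrak a).
$$
Since $(F,B_F)$ is canonical, $e_1\le1$. Since $e(\mathfrak a)$ is the local intersection number of two general members, $e_2\le B_F^2=k$. The inequality of Demailly and Pham \cite{DP14} in dimension two reads
$$
\lct_p(\mathfrak a)\ge\frac1{\ord_p\mathfrak a}+\frac{\ord_p\mathfrak a}{e(\mathfrak a)} .
$$
Therefore
$$
\frac la\,\lct_p(\mathfrak a)\ge\frac1{e_1}+\frac{e_1}{e_2}\ge\frac1{e_1}+\frac{e_1}k\ge1+\frac1k,
$$
because $\frac1x+\frac xk$ is decreasing on $(0,1]$.
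\end{proof}

\subsection{General families of hypersurfaces}

The last lemma is needed only for Corollary \ref{c-hyp}.

\begin{lem}\label{l-bertini}
Let $P_0,\dots,P_s$ be non-zero homogeneous polynomials of degree $q\ge 1$ on a vector space $R$. Let $\Phi$ be a general section of $R\otimes\OO_{\PP^m}(r)$, where $r\ge1$, and let $\mathfrak b$ be the ideal sheaf generated by the $P_j(\Phi)$. Then
$$
a(E,\PP^m,0)-1\ge\frac1q\ord_E\mathfrak b
$$
for every exceptional divisor $E$ over $\PP^m$. Moreover, given a closed cone in $R$ of codimension at least $2$, its preimage under a general $\Phi$ has codimension at least $2$.
\end{lem}

\begin{proof}
Let $S$ be the space of sections. After trivialising $\OO(r)$ locally, the evaluation map $\PP^m\times S\to R$ is smooth. Thus the universal ideal on $\PP^m\times S$ has order at most $q$ at every point. A pair of multiplicity at most $1$ on a smooth variety is canonical \cite[3.14]{Ko97}, so the inequality holds on $\PP^m\times S$. Restricting a log resolution to a general fibre over $S$ gives the first claim. The second follows by counting dimensions.
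\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{t-lcy}]
\emph{Step 1.} Put $\kappa=\frac{c-1}{c(d+1)v}$. By \cite{BDPP13}, it is enough to show that the pullback of $M_{\tilde Z}-\kappa\lambda$ to any smooth higher model has non-negative degree on general complete intersection curves of very ample divisors. Both divisors are compatible with pullback, so we rename this model $\tilde Z$. Let $C\subset\tilde Z$ be such a curve; if $\dim Z=1$, then $C=\tilde Z$.

Take a resolution $W\to X$ with a morphism $h\colon W\to\tilde Z$, and let $K_W+B_W$ be the pullback of $K_X+B$. Choose a reduced divisor $P$ on $\tilde Z$ and an open set $U\subset\tilde Z$, with complement of codimension at least $2$, such that after further blowing up $W$ the following hold over $U$:
\begin{itemize}
\item $P$ is smooth, and $\operatorname{Supp}B_W\cup h^{-1}P$ has simple normal crossings;
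\item $(W,\operatorname{Supp}B_W)$ is log smooth over $U\setminus P$;
\item each stratum contained in $h^{-1}P$ is smooth over $P$.
\end{itemize}
A general $C$ lies in $U$ and meets $P$ transversally. So $W_C=h^{-1}C$ is smooth, and the above divisors restrict to simple normal crossing divisors on it with unchanged multiplicities. Thus the discriminant divisor of $(W_C,B_W|_{W_C})\to C$ is $B_{\tilde Z}|_C$. Since $K_{W_C/C}=K_{W/\tilde Z}|_{W_C}$, its moduli divisor is $M_{\tilde Z}|_C$.\\

\emph{Step 2.} Over an open subset of $C$, the morphism $X\to Z$ restricts to a K-semistable family. By \ref{ss-moduli}, after a finite base change $\nu\colon C'\to C$ it extends to a K-semistable family $Y\to C'$. Let $B_Y$ be the closure of the divisor induced by $B$ on the generic fibre. Then $K_Y+B_Y$ is $\Q$-linearly equivalent to a vertical divisor. As the fibres are irreducible, $K_Y+B_Y\sim_\Q0/C'$.

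By Step 1 and \ref{ss-cbf}, the moduli divisor of $(Y,B_Y)\to C'$ has degree $\deg\nu\cdot(M_{\tilde Z}\cdot C)$. The moduli map of $Y\to C'$ agrees with $\mu\circ\nu$ on an open set, hence everywhere, so
$$
-(-K_{Y/C'})^{d+1}=\deg\nu\cdot(\lambda\cdot C).
$$
Proposition \ref{p-curve} now gives $\kappa\,\lambda\cdot C\le M_{\tilde Z}\cdot C$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t-general} and \ref{t-dp}]
\emph{Step 1.} We fix the constants. Let $v$ be the anti-canonical volume of a general fibre. For Theorem \ref{t-general}, take $c=c_d$ and $v_d$ from Lemma \ref{l-lct}, and put
$$
\epsilon=\frac{c_d-1}{c_d(d+1)v_d}.
$$
In Theorem \ref{t-dp} we have $d=2$ and $v=k$, and the generic fibre is rigid by \ref{ss-rigid}. The number $\frac{c-1}{3kc}$ tends to $\frac1{3k(k+1)}$ as $c$ tends to $1+\frac1k$. So we can choose a rational $c\in(1,1+\frac1k)$ for which it is at least the given $\epsilon$. In both cases
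$$
\kappa:=\frac{c-1}{c(d+1)v}\ge\epsilon .
$$
Since $\lambda$ is nef, $K_{\tilde Z}+\kappa\lambda$ is pseudo-effective.\\

\emph{Step 2.} Let $X\bir X'$ be a birational map to a Mori fibre space $f'\colon X'\to Z'$. Choose an ample divisor $A'$ on $Z'$, zero if $Z'$ is a point, such that
$$
H'=-K_{X'}+f'^*A'
$$
is ample. Let $W$ be a common resolution of $X$ and $X'$, and let $H$ be the pullback of $H'$ to $W$. As $X'$ is terminal, $K_W+H$ is the pullback of $A'$ plus an effective divisor exceptional over $X'$. So the section rings of $K_W+H$ and $A'$ agree in sufficiently divisible degrees. For $s<1$ the divisor $K_W+sH$ is not pseudo-effective, because its pushdown to $X'$ is anti-ample over $Z'$.

Apply Lemma \ref{l-mmp} to $W$ and $H$. We get a number $a\le1$, a Mori fibre space $g\colon V\to T$ with $T\to Z$ birational, and a big boundary $B$ with $K_V+B\sim_\Q g^*D$. The base $T$ is $\Q$-factorial \cite[Corollary 3.18]{KM98}. The fibrations $V\to T$ and $X\to Z$ have isomorphic generic fibres, so they have the same moduli map. By Lemma \ref{l-lct}, $(F,cB|_F)$ is klt for a general fibre $F$ of $g$.\\

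\emph{Step 3.} We show that $D$ is big. As $B$ is big, we can write $B\sim_\Q g^*A+E$ with $A$ an ample $\Q$-divisor on $T$ and $E\ge0$. For a small rational $u>0$, put $\Omega=(1-u)B+uE$. Then $(F,c\,\Omega|_F)$ is still klt, and
$$
K_V+\Omega\sim_\Q g^*(D-uA).
$$
Apply Theorem \ref{t-lcy} to $(V,\Omega)\to T$, taking for $\tilde Z$ a sufficiently high resolution of $T$. Together with Step 1, it shows that
$$
K_{\tilde Z}+M_{\tilde Z}=(K_{\tilde Z}+\kappa\lambda)+(M_{\tilde Z}-\kappa\lambda)
$$
is pseudo-effective. So is its pushdown $K_T+M_T$. The discriminant divisor $\Omega_T$ is effective, hence
$$
D\sim_\Q uA+\Omega_T+K_T+M_T
$$
is big.\\

\emph{Step 4.} By Step 3 and Lemma \ref{l-mmp}, $K_W+aH$ is pseudo-effective, so $a=1$ by Step 2. Consider the subfield of $\C(W)$ generated by ratios of sections of sufficiently divisible multiples of $K_W+H$. It is $\C(Z')$ because $A'$ is ample, and it is $\C(T)=\C(Z)$ because $D$ is big. This proves (1).

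The generic fibre of $X'\to Z'$ is now a Mori fibre space over $\C(Z)$, birational to the generic fibre of $X\to Z$. By rigidity the two are isomorphic. Such an isomorphism differs from the given map $X\bir X'$ by a birational self-map of $X$ over $Z$, so $X\to Z$ is birationally rigid. Finally, projective space is a Mori fibre space over a point while $\dim Z\ge1$, so $X$ is not rational by (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-cubic}]
Let $\sigma\colon\tilde Z\to Z$ be a resolution of the map to the GIT quotient of cubic surfaces. It is a moduli model. Let $\tilde\Delta$ be the birational transform of $\Delta$. By \ref{ss-cubics}, the discriminant defines an effective $\Q$-divisor $\Gamma\sim_\Q4\lambda$.

Near the generic point of a component of $\Delta$, the anti-canonical system embeds $X$ as a family of GIT semistable cubic surfaces. There $\Gamma$ is the divisor of the discriminant of the defining form, which vanishes along that component. Thus $\Gamma\ge\tilde\Delta$. Since $(Z,t\Delta)$ is canonical,
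$$
K_{\tilde Z}+4t\lambda\sim_\Q K_{\tilde Z}+t\Gamma\ge K_{\tilde Z}+t\tilde\Delta\ge\sigma^*(K_Z+t\Delta).
$$
So $K_{\tilde Z}+4t\lambda$ is pseudo-effective. As $4t<\frac1{36}$, Theorem \ref{t-dp} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-hyp}]
By the Bertini and Lefschetz theorems, $X\to\PP^m$ is a Mori fibre space. It is defined by a general section $\Phi$ of $R\otimes\OO(r)$, where $R$ is the space of forms of degree $n$ in $n+1$ variables.

(1) Let $\Delta$ be the divisor of the discriminant of $\Phi$. It is reduced, by Bertini, and has degree $32r$. Apply Lemma \ref{l-bertini} to the discriminant. It shows that $(\PP^m,t\Delta)$ is canonical for $t\le\frac1{32}$, and that the fibres over general points of $\Delta$ have a single node. Take $t=\frac{m+1}{32r}$. Then $K_{\PP^m}+t\Delta\equiv0$, and $t<\frac1{144}$ because $2r>9(m+1)$. Now use Corollary \ref{c-cubic}.

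(2) The generic fibre is rigid and the general fibres are K-stable, by \ref{ss-rigid}. Choose $j$ such that $j\Lambda$ is very ample. The moduli map of the universal hypersurface is not constant. In the embedding by $j\Lambda$ it is therefore given by homogeneous polynomials $P_0,\dots,P_s$ on $R$ of some degree $q\ge1$, without common factor. Take $\epsilon$ from Theorem \ref{t-general} for $d=n-1$, and decrease it so that $\epsilon\le j/q$. The numbers $j,q,\epsilon$ depend only on $n$.

Let $\mathfrak b$ be the ideal of Lemma \ref{l-bertini}; its zero set has codimension at least $2$. Let $\sigma\colon\tilde Z\to\PP^m$ be a log resolution with $\mathfrak b\cdot\OO_{\tilde Z}=\OO_{\tilde Z}(-G)$, and let $H$ be a hyperplane in $\PP^m$. Then $\tilde Z$ is a moduli model and $j\lambda\sim_\Q qr\,\sigma^*H-G$. By the lemma, $K_{\tilde Z}-\sigma^*K_{\PP^m}-\frac\epsilon jG$ is effective. Hence $K_{\tilde Z}+\epsilon\lambda$ is pseudo-effective as soon as $\frac{\epsilon q}j\,r\ge m+1$. So we can take $N=\frac j{\epsilon q}$.
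\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AK22]{AK22} H. Abban, I. Krylov. \emph{Birational rigidity of orbifold degree 2 del Pezzo fibrations}. Nagoya Math. J. 248 (2022).

\bibitem[Am04]{Am04} F. Ambro. \emph{Shokurov's boundary property}. J. Differential Geom. 67 (2004).

\bibitem[AGP06]{AGP06} C. Arezzo, A. Ghigi, G. P. Pirola. \emph{Symmetries, quotients and K\"ahler-Einstein metrics}. J. Reine Angew. Math. 591 (2006).

\bibitem[B21]{B21} C. Birkar. \emph{Singularities of linear systems and boundedness of Fano varieties}. Ann. of Math. 193 (2021).

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, J. McKernan. \emph{Existence of minimal models for varieties of log general type}. J. Amer. Math. Soc. 23 (2010).

\bibitem[BJ20]{BJ20} H. Blum, M. Jonsson. \emph{Thresholds, valuations, and K-stability}. Adv. Math. 365 (2020).

\bibitem[BX19]{BX19} H. Blum, C. Xu. \emph{Uniqueness of K-polystable degenerations of Fano varieties}. Ann. of Math. 190 (2019).

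\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell. \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}. J. Algebraic Geom. 22 (2013).

\bibitem[CP21]{CP21} G. Codogni, Z. Patakfalvi. \emph{Positivity of the CM line bundle for families of K-stable klt Fano varieties}. Invent. Math. 223 (2021).

\bibitem[Co00]{Co00} A. Corti. \emph{Singularities of linear systems and 3-fold birational geometry}. In: Explicit birational geometry of 3-folds, Cambridge Univ. Press (2000).

\bibitem[dF13]{dF13} T. de Fernex. \emph{Birationally rigid hypersurfaces}. Invent. Math. 192 (2013); erratum, 203 (2016).

\bibitem[DP14]{DP14} J.-P. Demailly, H. H. Pham. \emph{A sharp lower bound for the log canonical threshold}. Acta Math. 212 (2014).

\bibitem[Fn17]{Fn17} O. Fujino. \emph{Notes on the weak positivity theorems}. Adv. Stud. Pure Math. 74 (2017).

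\bibitem[Ft19]{Ft19} K. Fujita. \emph{K-stability of Fano manifolds with not small alpha invariants}. J. Inst. Math. Jussieu 18 (2019).

\bibitem[FO18]{FO18} K. Fujita, Y. Odaka. \emph{On the K-stability of Fano varieties and anticanonical divisors}. Tohoku Math. J. 70 (2018).

\bibitem[Gr00]{Gr00} M. Grinenko. \emph{Birational properties of pencils of del Pezzo surfaces of degrees 1 and 2}. Sb. Math. 191 (2000).

\bibitem[Ha24]{Ha24} M. Hattori. \emph{Minimizing CM degree and specially K-stable varieties}. Int. Math. Res. Not. (2024).

\bibitem[Is96]{Is96} V. Iskovskikh. \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}. Russian Math. Surveys 51 (1996).

\bibitem[Ka07]{Ka07} M. Kawakita. \emph{Inversion of adjunction on log canonicity}. Invent. Math. 167 (2007).

\bibitem[Ko97]{Ko97} J. Koll\'ar. \emph{Singularities of pairs}. Proc. Sympos. Pure Math. 62, Part 1 (1997).

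\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori. \emph{Birational geometry of algebraic varieties}. Cambridge Univ. Press (1998).

\bibitem[Kr18]{Kr18} I. Krylov. \emph{Birational geometry of del Pezzo fibrations with terminal quotient singularities}. J. London Math. Soc. 97 (2018).

\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu, Z. Zhuang. \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}. Ann. of Math. 196 (2022).

\bibitem[OSS16]{OSS16} Y. Odaka, C. Spotti, S. Sun. \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler-Einstein metrics}. J. Differential Geom. 102 (2016).

\bibitem[Ok20]{Ok20} T. Okada. \emph{On birational rigidity of singular del Pezzo fibrations of degree 1}. J. London Math. Soc. 102 (2020).

\bibitem[Pu98]{Pu98} A. Pukhlikov. \emph{Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces}. Izv. Math. 62 (1998).

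\bibitem[Pu15]{Pu15} A. Pukhlikov. \emph{Birationally rigid Fano fibre spaces. II}. Izv. Math. 79 (2015).

\bibitem[Sa82]{Sa82} V. Sarkisov. \emph{On conic bundle structures}. Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[SC11]{SC11} V. Shokurov, S. R. Choi. \emph{Geography of log models: theory and applications}. Cent. Eur. J. Math. 9 (2011).

\bibitem[Ti90]{Ti90} G. Tian. \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}. Invent. Math. 101 (1990).

\bibitem[X25]{Xu25} C. Xu. \emph{K-stability of Fano varieties}. Cambridge Univ. Press (2025).

\bibitem[XZ20]{XZ20} C. Xu, Z. Zhuang. \emph{On positivity of the CM line bundle on K-moduli spaces}. Ann. of Math. 192 (2020).

\end{thebibliography}

\end{document}
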